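# Sobolev regularity of the complex Green operator and the Diederich–Fornæss index

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove exact regularity of the complex Green operator on abstract pseudoconvex CR manifolds under a pointwise condition that is strictly weaker than that of Khanh and Raich. The method also applies to the $\bar\partial$-Neumann problem. It shows that Diederich–Fornæss index one implies exact regularity for both problems, in every dimension and with no assumption on the Levi eigenvalues. The resulting Sobolev range for the Bergman projection is sharp on every worm domain.

## 1. Introduction

Let $M$ be a smooth compact CR manifold of hypersurface type and dimension $2n+1$, with a Hermitian metric and a smooth volume form. We assume that $M$ is pseudoconvex-oriented: the bundle $HM=\operatorname{Re}T^{1,0}M$ is the kernel of a real 1-form $\theta$ whose Levi form $\ell(L,L')=i\theta([L,\bar L'])$ is nonnegative. Let $\mathcal N\subset T^{1,0}M$ be the set of null vectors of $\ell$, and let $G_q$ be the complex Green operator on $(0,q)$-forms.

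Throughout, $\Omega\subset\mathbb C^{n+1}$ is a smooth bounded pseudoconvex domain, with Bergman projections $P_q$ and $\bar\partial$-Neumann operators $N_q$. An operator is *exactly regular* if it is bounded on every $L^2$-Sobolev space of order $s\ge0$.

### 1.1. Known results

Let $1\le q_0\le n/2$, and suppose that $M$ has a function that is strictly CR-plurisubharmonic on $(0,q_0)$-forms. Khanh and Raich [KR, Theorem 1.1], extending Straube and Zeytuncu [SZ], proved that $G_q$ is exactly regular for $q_0\le q\le n-q_0$ under the following condition.

> **(KR)** There is a constant $C$ with this property. For each $\varepsilon>0$ there are a function $\lambda_\varepsilon$, a real vector field $T_\varepsilon$ and a constant $A_\varepsilon$, with $|\lambda_\varepsilon|\le C$ and $C^{-1}\le\theta(T_\varepsilon)\le C$, such that at each point any $q_0$ eigenvalues of $\mathcal L_{\lambda_\varepsilon}+A_\varepsilon\ell$ have sum at least $\varepsilon^{-1}|\mathrm{Lie}_{T_\varepsilon}\theta|^2$.

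Here $\mathcal L_\lambda$ is the tangential complex Hessian.

The Diederich–Fornæss index $DF(\Omega)$ is the supremum of the $\eta\in(0,1)$ such that $-(-\rho)^\eta$ is plurisubharmonic in $\Omega$ near $b\Omega$, for some smooth defining function $\rho$. The Steinness index $S(\Omega)\in[1,\infty]$ is the infimum of the $\eta>1$ such that some $\rho^\eta$ is plurisubharmonic outside $\bar\Omega$ near $b\Omega$.

It is conjectured that $DF(\Omega)=1$ implies regularity, for both $N_q$ and $G_q$ (see [GS, §1]). The best results known to me are these.

- Kohn [K2], Harrington [Ha] and Pinton–Zampieri [PZ] obtain regularity under additional control of the defining functions as $\eta\to1$.
- Liu and Straube [LS] prove the conjecture for $N_q$, $q\ge q_0$, when the $q_0$-sums of Levi eigenvalues are comparable. This includes domains in $\mathbb C^2$.
- Gupta and Straube [GS] prove it for $G_q$, $q_0\le q\le n-q_0$, when $n\ge2$ and the eigenvalue comparability condition $D(q_0)$ holds.
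- For a general index, Berndtsson and Charpentier [BC] prove that $P_0$ is bounded on $W^s(\Omega)$ for $0\le s<DF(\Omega)/2$.

### 1.2. New results

Call a real vector field $T$ *transversal* if $\theta(T)>0$. Its D'Angelo $(1,0)$-form (cf. [BS]) is
$$\omega_T(L)=\theta([T,L])/\theta(T),\qquad L\in T^{1,0}M .$$
We write $\partial$ for $\partial_b$ on $M$. Then $\omega_{e^{-h}T}=\omega_T+\partial h$.

For a $(1,0)$-form $\beta$, let $|\beta|^2$ denote the Hermitian form $L\mapsto|\beta(L)|^2$. Extend $\beta$ to a 1-form annihilating $T^{0,1}M$, and let $C_\beta$ be the Hermitian form $\frac12d(\bar\beta-\beta)(L,\bar L')$. On $\mathcal N$ it does not depend on the extension:
$$C_\beta(L)=\operatorname{Re}\big(\bar L\beta(L)+\beta([L,\bar L]^{1,0})\big).\tag{1}$$
In particular $C_{\partial\psi}=\mathcal L_\psi$ on $\mathcal N$.

For Hermitian forms, $h\ge_q h'$ means that $h-h'$ has nonnegative trace on every $q$-dimensional subspace of every $\mathcal N_x$. Define $>_q$ similarly.

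**Definition.** Let $\mathfrak s_q(M)\in[0,\infty]$ be the supremum of the $s\ge0$ for which there are a transversal $T$, a real constant $\tau$ and a smooth real function $\psi$ such that
$$C_\beta\ \ge_q\ |\beta|^2+s^2|\omega_T|^2,\qquad \beta=\tau\omega_T+\partial\psi .\tag{2}$$

No bounds on $T$, $\tau$ or $\psi$ are required. The number $\mathfrak s_1(M)$ is a CR invariant.

**Theorem A.** *Let $1\le q_0\le n/2$. Suppose that $C_{\partial\lambda}>_{q_0}0$ for some smooth real $\lambda$, and that $\mathfrak s_{q_0}(M)=\infty$. Then for $q_0\le q\le n-q_0+1$ the operator $\bar\partial_b:L^2_{0,q-1}\to L^2_{0,q}$ has closed range, and the following are exactly regular:*

- *the orthogonal projections onto its kernel and its range;*
- *its canonical solution operator $K_q$, and the adjoint $K_q^*$.*

*Consequently $G_q$ is exactly regular for $q_0\le q\le n-q_0$, and also for $q=0,n$ if $q_0=1$.*

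*If $\mathfrak s_{q_0}(M)$ is finite, these operators are bounded on $H^s$ for $|s|<\mathfrak s_{q_0}(M)/\kappa$, with the constant $\kappa$ defined in §4. The conclusions also hold for $n=q_0=1$ if $\bar\partial_b$ is assumed to have closed range.*

The strictly CR-plurisubharmonic function of [KR] can serve as $\lambda$. Every operator in [KR, Theorem 1.1] is a sum of products of the operators above.

**Theorem B.** *Let $1\le q_0\le n$ and $q_0\le q\le n+1$. Then $P_{q-1}$, $N_q$, $\bar\partial^*N_q$ and $\bar\partial N_q$ are bounded on $W^s(\Omega)$ for $0\le s<\mathfrak s_{q_0}(b\Omega)$.*

**Theorem C.**

*(a) Condition (KR) implies $\mathfrak s_{q_0}(M)=\infty$. The converse is false.*

*(b) For every $\Omega$,*
$$\mathfrak s_1(b\Omega)\ \ge\ \frac12\left(\frac{DF(\Omega)}{1-DF(\Omega)}+\frac{S(\Omega)}{S(\Omega)-1}\right),$$
*where $1/0=\infty$, and the second term is omitted if $S(\Omega)=\infty$.*

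*(c) For the smooth worm domain $\mathcal W_\mu$ with critical annulus $\{z_1=0,\ |\log|z_2|^2|\le\mu\}$, one has $\mathfrak s_1(b\mathcal W_\mu)\ge\pi/(2\mu)$.*

On $b\Omega$ we may take $\lambda=|z|^2$, and $\bar\partial_b$ has closed range also when $n=1$ [BSh, K1]. Barrett [Ba] proved that $P_0$ is unbounded on $W^s(\mathcal W_\mu)$ for $s\ge\pi/(2\mu)$. We therefore obtain the following.

**Corollary.**

1. *If $DF(\Omega)=1$ or $S(\Omega)=1$, then the complex Green operators, Szegő projections, $\bar\partial$-Neumann operators and Bergman projections are exactly regular in all degrees.*
2. *On every $\Omega$, the operators $P_q$ and $N_q$ are bounded on $W^s$ for $0\le s<\dfrac{DF(\Omega)}{2(1-DF(\Omega))}$.*
3. *For $s\ge0$, the Bergman projection $P_0$ is bounded on $W^s(\mathcal W_\mu)$ if and only if $s<\pi/(2\mu)$.*

Part 1 proves the conjecture, and part 3 shows that Theorem B is sharp. I do not claim that $\kappa$ is optimal or that (2) is necessary for regularity.

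**Method.** Commuting derivatives with $\bar\partial$ and $\bar\partial^*$ produces exterior and interior multiplication by $\omega_T$. Curvature controls only the interior product, and [LS, GS] use comparability to handle the exterior one. We instead compare the $H^s$ and $H^{-s}$ complexes with a third, positively curved complex, in such a way that only the controlled product occurs.

Moving between weights in this manner is inspired by [BC]. The term $|\beta|^2$ in (2) goes back to McNeal's self-bounded gradients [Mc]; see also [Ha]. The microlocal decomposition is Kohn's [K1].

## 2. Proof of Theorem C

**Condition (KR) implies $\mathfrak s_{q_0}=\infty$.** We have $(\mathrm{Lie}_T\theta)(L)=-\theta(T)\omega_T(L)$. So (KR) gives $C_{\partial\lambda_\varepsilon}\ge_{q_0}c\varepsilon^{-1}|\omega_{T_\varepsilon}|^2$, with $c>0$ independent of $\varepsilon$. Put $\psi=e^{\lambda_\varepsilon-C}\in[e^{-2C},1]$. Then
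$$C_{\partial\psi}=\psi\big(C_{\partial\lambda_\varepsilon}+|\partial\lambda_\varepsilon|^2\big)\ \ge_{q_0}\ |\partial\psi|^2+ce^{-2C}\varepsilon^{-1}|\omega_{T_\varepsilon}|^2 .$$
Thus (2) holds for arbitrarily large $s$.

**Part (b).** Inequality (4) below is due to Liu [Li] and Yum [Y]; see also [AY]. We include a proof to fix signs.

Let $\rho$ be a defining function and $\mathcal H=\partial\bar\partial\rho$. Let $Z$ and $L$ be $(1,0)$ fields with $Z\rho=1$ and $L\rho=0$ near $M=b\Omega$. Take $\theta=-i\partial\rho|_M$, $T=i(Z-\bar Z)$ and $\omega=\omega_T$. Cartan's formula gives
$$\omega(L)=\partial\rho([L,\bar Z])=\mathcal H(L,\bar Z).\tag{3}$$

Suppose that $L_x\in\mathcal N$, and put $f=\mathcal H(L,\bar L)$. Since $f|_M$ attains its minimum $0$ at $x$, the quotient $f/\rho$ tends to the real number $\bar Zf(x)$ along the normal.

At $x$, the bracket $[L,\bar L]$ is complex tangential, and $\mathcal H(L,\cdot)$ annihilates complex tangential vectors. Hence $d\mathcal H(L,\bar L,\bar Z)=0$ reduces to
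$$-\bar L\mathcal H(L,\bar Z)+\bar Zf-\mathcal H([L,\bar L],\bar Z)+\mathcal H([L,\bar Z],\bar L)=0 .$$
By (1) and (3), this gives $\bar Zf=C_\omega(L)-|\omega(L)|^2$ at $x$.

In the definition of either index, plurisubharmonicity means that $\mathcal H+(\eta-1)\rho^{-1}|\partial\rho|^2\ge0$ on one side of $M$. On that side,
$$|\mathcal H(L,\bar Z)|^2\le f\,\big(\mathcal H(Z,\bar Z)+(\eta-1)/\rho\big).$$
Passing to the limit gives $|\omega(L)|^2\le(\eta-1)\bar Zf(x)$. Equivalently,
$$C_{a\omega}\ge_1|a\omega|^2,\qquad a=\eta/(\eta-1).\tag{4}$$

Apply this to an interior exponent with defining function $\rho_1$, and to an exterior exponent with defining function $\rho_2=e^h\rho_1$, using $Z_2=Z_1/(Z_1\rho_2)$. We get $a_1<0<a_2$ and $\omega_2=\omega_1+\partial h$. If $S(\Omega)=\infty$, take $a_2=0$ and $h=0$. Put
$$\beta=\tfrac12(a_1\omega_1+a_2\omega_2),\qquad s=\tfrac12(a_2-a_1),\qquad T=e^{-a_2h/(2s)}T_1 .$$
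Then $s\omega_T=\frac12(a_2\omega_2-a_1\omega_1)$, and $\beta$ has the form required in (2). By (4) and the parallelogram law,
$$C_\beta\ge_1\tfrac12\big(|a_1\omega_1|^2+|a_2\omega_2|^2\big)=|\beta|^2+s^2|\omega_T|^2 .$$
This proves (b).

**Part (c).** Let $t=\log|z_2|^2$. The worm has defining function $|z_1-e^{it}|^2-1+\phi(t)$, where $\phi^{-1}(0)=[-\mu,\mu]$. It is strictly pseudoconvex off the critical annulus. On the annulus, $\mathcal N=\mathbb C\,\partial_{z_2}$, and (3) gives $\omega=i\partial t$ on $\mathcal N$.

For $s<\pi/(2\mu)$, choose $\psi$ equal to $-\log\cos(st)$ near the annulus. Then $C_{\partial\psi}-|\partial\psi|^2=s^2|\partial t|^2=s^2|\omega|^2$ on $\mathcal N$, which proves (c).

**The converse in (a) fails.** In $\mathbb C^3$, let $g=g_0(|z_3|^2)$, where $g_0$ is smooth, vanishes on $(-\infty,1]$, and has $g_0''>0$ on $(1,\infty)$. The function
$$\rho=|z_1-e^{it}|^2-1+t^4+g^4e^{t^2}$$
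defines a smooth bounded domain, on whose closure $|t|\le1$. With a local branch $\vartheta=\arg z_2$,
$$e^{2\vartheta}\rho=|z_1z_2^{-i}|^2-2\operatorname{Re}(z_1z_2^{-2i})+e^{2\vartheta}t^4+g^4e^{t^2+2\vartheta}.$$

Use the coordinate $\zeta=\log z_2$. The third term has $\zeta\bar\zeta$-derivative $e^{2\vartheta}(12t^2+t^4)$. The last term is flat on $\{|z_3|\le1\}$. For $|z_3|>1$ it is strictly plurisubharmonic in $(\zeta,z_3)$: positivity of its Hessian determinant follows from $12(2+y)>16y$, where $y=1+4t^2\le5$.

So the boundary is pseudoconvex, and:

- $\mathcal N=0$ where $|z_3|>1$;
- $\mathcal N=\operatorname{span}(\partial_{z_2},\partial_{z_3})$ on $\Gamma=\{z_1=0,\ |z_2|=1,\ |z_3|\le1\}$;
- $\mathcal N=\mathbb C\,\partial_{z_3}$ at the remaining boundary points.

On $\mathcal N$ we have $\omega=i\partial t$, $\partial(t^2)=0$ and $C_{\partial(t^2)}=2|\partial t|^2$. Taking $\psi=s^2t^2$ shows that $\mathfrak s_1=\infty$.

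Suppose that (KR) held with $q_0=1$. The component of $T_\varepsilon$ in $HM$ does not affect $\omega_{T_\varepsilon}$ on $\mathcal N$. So $\omega_{T_\varepsilon}=i\partial t+\partial h_\varepsilon$ there, for some real $h_\varepsilon$. Thus $2\operatorname{Re}\omega_{T_\varepsilon}$ has period $-4\pi$ on each circle $\Gamma\cap\{z_3=\text{const}\}$, and the mean of $|\mathrm{Lie}_{T_\varepsilon}\theta|^2$ on each circle is bounded below.

The means of $\lambda_\varepsilon$ over these circles would then be uniformly bounded functions on the unit disc with Laplacian at least $c/\varepsilon$. This is impossible. $\square$

The Levi eigenvalues of this example are not comparable, so [GS] does not apply to it either.

## 3. Estimates along sequences

### 3.1. Three settings

We treat three settings simultaneously. In the third, $M=b\Omega$, $r$ is the signed distance to $M$, $r_0>0$ is small, and $|dz_k|=1$.

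| Setting | Space $X$ | Operator $D$ | Level of a $(0,p)$-form |
|---|---|---|---|
| $(+)$ | $M$ | $\bar\partial_b$ | $p$ |
| $(-)$ | $M$ | $\bar\partial_b^*$ | $n-p$ |
| $(\Omega)$ | $\{-r_0<r<0\}$ | $\bar\partial$ | $p$ |

Thus $D$ raises the level by one. We give $D$ its maximal domain. By Friedrichs' lemma, the forms smooth on $\bar X$ are a core. Let $D^*$ be the Hilbert space adjoint, and give $\mathcal V=\operatorname{Dom}D\cap\operatorname{Dom}D^*$ the graph norm.

In $(\Omega)$, the $(1,0)$-forms and Hermitian forms are those of $\mathbb C^{n+1}$ over $\bar X$. The form $C_\gamma$ is defined by the same formula as before, and it satisfies (1) on $\mathcal N$.

For a $(1,0)$-form $\gamma$, put $m(\gamma)=\bar\gamma\wedge$ in $(+)$ and $(\Omega)$, and $m(\gamma)=-(\bar\gamma\wedge)^*$ in $(-)$. Then $e^{-\psi}De^\psi=D+m(\partial\psi)$ for real $\psi$. Put
$$Q_\gamma(w)=\|(D+m(\gamma))w\|^2+\|(D^*+m(\gamma)^*)w\|^2 .$$

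Let $L_k$ be a local orthonormal $(1,0)$ frame, and let $e_k$ be exterior multiplication by the $(0,1)$-form dual to $\bar L_k$. For a Hermitian form $h$, set
$$\hat h=\sum h_{jk}e_ke_j^*\ \text{ in }(+),(\Omega),\qquad \hat h=\sum h_{jk}e_j^*e_k\ \text{ in }(-).$$
At level $p$, the eigenvalues of $\hat h$ are the sums of $p$ eigenvalues of $h$. If $h=|\gamma|^2$, then $\hat h=m(\gamma)m(\gamma)^*$.

**Cutoffs.** Let $\Sigma^\pm=\pm\mathbb R_{>0}\theta$ and $\Sigma=\Sigma^+\cup\Sigma^-$. The operator $\bar\partial_b+\bar\partial_b^*$ is elliptic off $\Sigma$. Fix a real field $T_0$ with $\theta(T_0)=1$.

In $(\pm)$, fix a self-adjoint, degree-preserving, classical pseudodifferential operator $\Psi=\Psi^\pm$ of order zero with these properties:

- it is microlocally $I$ near $\Sigma^\pm$ and $0$ near $\Sigma^\mp$;
- its principal symbol is scalar, takes values in $[0,1]$, and is supported where $\pm\xi(T_0)\ge c|\xi|$.

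In $(\Omega)$, let $\Psi$ be a smooth function of $r$ with values in $[0,1]$, equal to $1$ near $0$ and to $0$ near $-r_0$. In all settings, put $\Phi=I-\Psi$.

Call a sequence $w_\nu$ *localized* if $w_\nu\rightharpoonup0$ in $L^2$ and $\|\Phi w_\nu\|\to0$. Call it *tame* if it is also bounded in $\mathcal V$. Multiplication by a smooth function preserves both properties. Convergence and $o(1)$ refer to the $L^2$ norm as $\nu\to\infty$, unless stated otherwise.

### 3.2. Conjugated complexes

Given a transversal $T$, write $\omega=\omega_T$. Choose a Riemannian metric on $M$ in which $T$ is a unit normal to $HM$. Let $\Lambda=(I+\nabla^*\nabla)^{1/2}$, where $\nabla$ is a degree-preserving connection on the $(0,*)$-forms of $M$, and the adjoint uses the given volume form. The principal symbol of $\Lambda$ is
$$|\xi|=\big(\xi(T)^2+|\xi_{HM}|^2\big)^{1/2}.$$

In $(\Omega)$, let $e_{n+1}=2\bar\partial r\wedge$. Write each form as $w'+e_{n+1}w''$, with $w',w''$ tangential. Identify $X$ with $M\times(-r_0,0)$ by the normal flow. Identify the tangential forms on each slice unitarily with those on $M$, smoothly in $r$ and preserving degree, and absorb the square root of the Jacobian. Let $\Lambda$ act on $w'$ and $w''$ separately on each slice. It is then self-adjoint, and it commutes with $\partial_r$, $e_{n+1}$ and $\Psi$.

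In every setting, let $H^s=\operatorname{Dom}\Lambda^s$ for $s\ge0$. In $(\Omega)$ this is the tangential Sobolev space. For real $\sigma$, put $D_\sigma=\Lambda^\sigma D\Lambda^{-\sigma}$ and $\Psi_\sigma=\Lambda^\sigma\Psi\Lambda^{-\sigma}$.

**Lemma 1.**

*(a) The operators $B_\sigma=D_\sigma-D$ and $\Psi_\sigma-\Psi$ are bounded on $L^2$ and norm-continuous in $\sigma$. The second is compact.*

*(b) Let $A=e^{-\phi}D_\sigma e^\phi$ with $\phi$ smooth and real. If $w_\nu\rightharpoonup0$ in $\mathcal V$, then $[A,\Psi]w_\nu\to0$ and $[A^*,\Psi]w_\nu\to0$.*

*(c) If $w_\nu$ is tame, then*
$$B_\sigma w_\nu=\sigma m(\omega)w_\nu+o(1),\qquad B_\sigma^*w_\nu=\sigma m(\omega)^*w_\nu+o(1).$$
*In $(\Omega)$, $\omega$ here denotes a suitable extension of $\omega_T$ to a $(1,0)$-form on $\bar X$.*

*Proof.* (a) By Seeley [Se], $\Lambda^z$ is a holomorphic family of classical operators with scalar principal symbol $|\xi|^z$. Hence $B_z=[\Lambda^z,D]\Lambda^{-z}$ and $\Psi_z-\Psi$ are holomorphic families of orders $0$ and $-1$.

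In $(\Omega)$ we have $\Psi_z=\Psi$. There $B_z$ is tangential and smooth in $r$, because locally
$$\bar\partial=\tfrac12e_{n+1}\partial_r+\sum_{k=1}^{n+1}e_kY_k+\text{(order zero)}.$$
Here every $Y_k$ is tangent to the slices, and $Y_k=\bar L_k$ for $k\le n$.

(b) In $(\pm)$, let $E$ be a classical operator of order zero whose principal symbol vanishes on $\Sigma$. That symbol is $O(|\xi_{HM}|/|\xi|)$. The sharp Gårding inequality for systems [Hö, §18.1] therefore gives
$$\|Ew\|^2\le C\big(\|(\bar\partial_b+\bar\partial_b^*)w\|_{-1}^2+\|w\|_{-1/2}^2\big).\tag{5}$$
By Rellich's lemma, $Ew_\nu\to0$. This applies to both commutators.

In $(\Omega)$, the commutators are multiplication operators with compact support in $X$. There the claim follows from interior ellipticity and Rellich's lemma.

(c) For a vector field $Y$, the operator $[\Lambda^\sigma,Y]\Lambda^{-\sigma}$ has principal symbol $\sigma\{|\xi|,\xi(Y)\}/|\xi|$. Along $\Sigma$, the functions $|\xi|$ and $|\xi(T)|$ agree together with their first derivatives. So on $\Sigma$ this symbol equals $\sigma\theta([T,Y])/\theta(T)$. The terms $[\Lambda^\sigma,e_k]\bar L_k\Lambda^{-\sigma}$ have principal symbols vanishing on $\Sigma$. Hence (5) applies to $B_\sigma-\sigma m(\omega)$ and its adjoint. This proves (c) in $(+)$, and taking adjoints gives $(-)$.

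In $(\Omega)$, make the same computation on each slice, using $[\Lambda^\sigma,e_{n+1}]=0$. The symbols $\{|\xi|,\xi(Y_k)\}/|\xi|$ are even and homogeneous of degree zero. Their values on the characteristic line of each slice therefore define a smooth form $\bar\omega$ on $\bar X$ that extends $\bar\omega_T$. For $E=B_\sigma-\sigma m(\omega)$ or its adjoint, Gårding's inequality on each slice gives
$$\|Ew\|^2\le C\Big(\sum_Y\|\Lambda^{-1}Yw\|^2+\|\Lambda^{-1/2}w\|^2\Big),$$
where finitely many fields $Y$ span the $(0,1)$ tangent spaces of the slices.

We may replace $w_\nu$ by $\Psi w_\nu$, extended by zero to $\Omega$. By the Morrey–Kohn–Hörmander identity ((8) below, with $\gamma=0$), its $\bar z$-derivatives are bounded in $L^2$. The field $\partial_r$ is the sum of a $(0,1)$ field and a field tangent to the slices. Hence $\Lambda^{-1}w_\nu$ is bounded in $W^1(X)$, and so tends to zero in $L^2$. Since $w_\nu$ and $Yw_\nu$ are bounded, interpolation shows that the right side above tends to zero. $\square$

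Each $A=e^{-\phi}D_\sigma e^\phi$ is thus a bounded perturbation of $D$. We regard it as a closed operator on $\operatorname{Dom}D$. It satisfies $A^2=0$ on a core, and hence on its domain. Consequently $(A^*)^2=0$ as well.

### 3.3. The basic estimate

**Lemma 2.** *There are constants $c_0>0$ and $C_0\ge0$ with the following property. Let $\gamma$ be a smooth $(1,0)$-form and $h$ a smooth Hermitian form. Suppose that $2C_\gamma-h$ has trace greater than $C_0$ on every $q_0$-plane in $\mathcal N$. Then there is $c>0$ such that every tame sequence of level at least $q_0$ satisfies*
$$c_0Q_\gamma(w_\nu)\ge(\hat hw_\nu,w_\nu)+c\|w_\nu\|^2+o(1).$$
*In $(\pm)$, $c_0=2$, and $C_0$ depends only on $M$, its metric and its volume form. In $(\Omega)$, $c_0=1$ and $C_0=0$.*

*Proof.* We first show that tame sequences satisfy
$$c_0Q_\gamma(w_\nu)+C_0\|w_\nu\|^2\ge2(\hat C_\gamma w_\nu,w_\nu)+o(1),\qquad \hat\ell w_\nu\to0 .\tag{6}$$
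We have $\Psi w_\nu=w_\nu+o(1)$. Also $\|\Psi f_\nu\|\le\|f_\nu\|+o(1)$ for weakly null $f_\nu$. By Lemma 1(b), it follows that $Q_\gamma(\Psi w_\nu)\le Q_\gamma(w_\nu)+o(1)$. So it suffices to estimate $\Psi w_\nu$.

*Settings $(\pm)$.* Extend $\gamma$ by $\gamma(T_0)=0$. Locally put $Z_k=\bar L_k\pm\overline{\gamma(L_k)}$ and $P=\sum e_kZ_k$. Then $P$ differs from $\bar\partial_b\pm\bar\gamma\wedge$ by a term of order zero independent of $\gamma$. The anticommutation relations give
$$P^*P+PP^*=\sum Z_k^*Z_k+\sum e_ke_j^*[Z_k,Z_j^*]=\sum Z_kZ_k^*-\sum e_j^*e_k[Z_k,Z_j^*].$$
Expand $[L_j,\bar L_k]$ in the frame, and express each $L_l$ and $\bar L_l$ through $Z_l^*$ and $Z_l$. This yields
$$[Z_k,Z_j^*]=-i\ell_{jk}T_0\pm2(C_\gamma)_{jk}+\sum_l(a_{jk}^lZ_l+b_{jk}^lZ_l^*)+f_{jk},$$
where $a$, $b$ and $f$ are independent of $\gamma$.

Use the first expression for $P^*P+PP^*$ in $(+)$ and the second in $(-)$. After integration by parts, the terms containing $a$ and $b$ are absorbed by $\sum\|Z_kw\|^2$ or $\sum\|Z_k^*w\|^2$, respectively, at the cost of $C\|w\|^2$. Summing with a fixed partition $\sum\chi_i^2=1$, we obtain for smooth $w$
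$$2Q_\gamma(w)+C\|w\|^2\ge2(\hat C_\gamma w,w)\pm\operatorname{Re}(-i\hat\ell\nabla_{T_0}w,w).$$
The connection here is fixed, and $C$ is independent of $\gamma$.

On the support of the principal symbol of $\Psi$, we have $\pm\xi(T_0)\hat\ell\ge c'|\xi|\hat\ell^{\,2}$ for some $c'>0$. Apply the last inequality to $\Psi w$ and use the sharp Gårding inequality:
$$2Q_\gamma(\Psi w)+C_0\|w\|^2\ge2(\hat C_\gamma\Psi w,\Psi w)+c'\|\hat\ell\Psi w\|_{1/2}^2 .\tag{7}$$
The constant $C_0$ is independent of $\gamma$ and $T$. By Friedrichs' lemma, (7) holds on $\mathcal V$. Together with Rellich's lemma, it gives (6).

*Setting $(\Omega)$.* Normalize $\ell$ using $r$. Extend it to a smooth nonnegative Hermitian form on $\mathbb C^{n+1}$ over $\bar X$ whose nonzero null vectors are exactly those of $\mathcal N$. This is achieved by adding $|\partial r|^2$ and $-r$ times the metric to a nonnegative extension. For smooth $w\in\operatorname{Dom}\bar\partial^*$ on $\Omega$ supported in $\{r>-r_0\}$,
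$$Q_\gamma(w)=\sum_k\|(\partial_{\bar z_k}+\bar\gamma_k)w\|^2+2(\hat C_\gamma w,w)+\int_M\langle\hat\ell w,w\rangle .\tag{8}$$
For $\gamma=0$ this is the Morrey–Kohn–Hörmander identity [St, Chapter 2]. The general case follows by expanding the squares and using, in the Euclidean frame,
$$\bar\partial\, m(\gamma)^*+m(\gamma)^*\bar\partial=\sum\gamma_k\partial_{\bar z_k}+\sum(\partial_{\bar z_k}\gamma_j)e_ke_j^* .$$
Smooth forms are dense in the graph norm, so (8) gives the first part of (6).

For $f=\hat\ell w$, identity (8) also bounds $\|f\|_{L^2(M)}$ and $\|\Delta f\|_{W^{-1}(\Omega)}$ by $C\|w\|_{\mathcal V}$. The standard estimate for the Dirichlet problem then bounds $\|f\|_{W^{1/2}(\Omega)}$. Rellich's lemma gives the second part of (6).

*Conclusion.* The trace of $\ell$ on a $q_0$-plane is nonnegative, and it vanishes only for planes in $\mathcal N$. By compactness of the Grassmann bundle, there are $t,c>0$ such that $2C_\gamma-h+t\ell$ has trace at least $C_0+c$ on every $q_0$-plane. Any $p\ge q_0$ of its eigenvalues then have sum at least $C_0+c$. Combining this with (6) proves the lemma. $\square$

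## 4. Comparing three complexes

In $(\pm)$, use a common $C_0$. Multiply the function $\lambda$ of Theorem A by a constant so that $2C_{\partial\lambda}$ has trace greater than $C_0$ on the $q_0$-planes in $\mathcal N$. Define
$$\kappa=4e^{2\operatorname{osc}\lambda}\ \text{ in }(\pm),\qquad\kappa=1\ \text{ in }(\Omega),$$
where $\operatorname{osc}\lambda=\max\lambda-\min\lambda$.

Fix $s\ge0$ with $\kappa s<\mathfrak s_{q_0}$, and choose $\kappa'>\kappa$ with $\kappa's<\mathfrak s_{q_0}$. Use (2) with $\kappa's$ in place of $s$, and divide $\beta$ by $\kappa'$. We obtain $T$ and $\beta=\tau\omega+\partial\psi$ such that
$$C_\beta\ge_{q_0}\kappa'\big(|\beta|^2+s^2|\omega|^2\big).\tag{9}$$
We also allow $s=0$ for any value of $\mathfrak s_{q_0}$, taking $\beta=0$. Put
$$\delta^2=c_0/\kappa'<1,\qquad\delta_1=\big(1-(1-\delta^2)^2\big)^{1/2}<1 .$$
We may assume that
$$\delta_1e^{\operatorname{osc}\lambda}<1.\tag{10}$$
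In $(\pm)$ this follows from $\delta_1^2\le4/\kappa'$. In $(\Omega)$, we take $\lambda$ to be a sufficiently small positive multiple of $|z|^2$, and we extend $\psi$ smoothly to $\bar X$.

Fix $\sigma\in[0,s]$, and define
$$A=e^{-\psi-\lambda}D_\tau e^{\psi+\lambda},\qquad A_1=e^{-\lambda}D_\sigma e^{\lambda},\qquad A_2=e^{-\lambda}D_{-\sigma}e^{\lambda}.$$
By Lemma 1(c), on tame sequences these operators act up to $o(1)$ as $D+m(\gamma)$, and their adjoints as $D^*+m(\gamma)^*$. The respective forms $\gamma$ are $\beta+\partial\lambda$, $\sigma\omega+\partial\lambda$ and $-\sigma\omega+\partial\lambda$.

By (9), Lemma 2 applies with $\gamma=\beta+\partial\lambda$ and
$$h=\kappa'\big(|\sigma\omega-\beta|^2+|\sigma\omega+\beta|^2\big)=2\kappa'\big(|\beta|^2+\sigma^2|\omega|^2\big).$$
It shows that tame sequences of level at least $q_0$ satisfy
$$\sum_{i=1}^2\|(A_i^*-A^*)w_\nu\|^2+c\|w_\nu\|^2\le\delta^2\big(\|Aw_\nu\|^2+\|A^*w_\nu\|^2\big)+o(1).\tag{11}$$

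Define a bounded sesquilinear form on $\mathcal V$ by
$$b(w,w')=(A_2^*w,A^*w')+(Aw,Aw').$$
Since $\delta<1$, inequality (11) and Cauchy–Schwarz give, for the same sequences and a new $c>0$,
$$\operatorname{Re}b(w_\nu,w_\nu)\ge c\|w_\nu\|_{\mathcal V}^2+o(1).\tag{12}$$

The next lemma is a Hodge-type decomposition that mixes two complexes. It needs no closed range assumption.

**Lemma 3.** *Every localized sequence $u_\nu$ of level $p\ge q_0-1$ can be written as*
$$u_\nu=z_\nu+A_2^*w_\nu ,$$
*where $w_\nu$ is tame, $z_\nu\in\operatorname{Dom}D$ is localized, $Aw_\nu\to0$ and $Az_\nu\to0$.*

*Proof.* Work in $\mathcal V$ at level $p+1$. Let $R$ be an injective compact operator on the $L^2$ forms of that level, and put
$$b_t(w,w')=b(w,w')+t(\Phi w,\Phi w')+t(Rw,Rw').$$

For some $t$, this form is coercive on $\mathcal V$. Otherwise there are $f_\nu$ with $\|f_\nu\|_{\mathcal V}=1$ and $\operatorname{Re}b_\nu(f_\nu,f_\nu)\le1/\nu$. Then $\Phi f_\nu\to0$ and $Rf_\nu\to0$. So $f_\nu$ is tame, which contradicts (12).

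Fix such a $t$. By Lax–Milgram, there are $w_\nu\in\mathcal V$ with
$$b_t(w_\nu,w')=(u_\nu,A^*w')\qquad\text{for all }w'\in\mathcal V .$$
The solution map is bounded and linear, so $w_\nu\rightharpoonup0$ in $\mathcal V$. By Lemma 1(b) and the compactness of $R$,
$$b_t(\Phi w_\nu,\Phi w_\nu)=b_t(w_\nu,\Phi^2w_\nu)+o(1)=(\Phi u_\nu,A^*\Phi w_\nu)+o(1)\to0 .$$
Thus $\Phi w_\nu\to0$ in $\mathcal V$. It follows that $w_\nu$ is tame and that $z_\nu=u_\nu-A_2^*w_\nu$ is localized. The equation now reads
$$(Aw_\nu,Aw')-(z_\nu,A^*w')=(g_\nu,w'),\qquad g_\nu=-t(\Phi^2+R^*R)w_\nu\to0 .$$

Let $\Pi$ be the orthogonal projection onto $\ker A$. Since $A^2=0$, the range of $I-\Pi$ lies in $\ker A^*$. For $f\in\operatorname{Dom}A^*$ we may therefore take $w'=\Pi f$. This gives $(z_\nu,A^*f)=-(\Pi g_\nu,f)$. Hence $z_\nu\in\operatorname{Dom}A$ and $Az_\nu=-\Pi g_\nu\to0$. Taking $w'=(I-\Pi)w_\nu$ gives $Aw_\nu\to0$. $\square$

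**Lemma 4.** *Let $v_\nu$ be localized of level $p$. Suppose that $D_\sigma v_\nu'\to0$ for some $v_\nu'=v_\nu+o(1)$ in $\operatorname{Dom}D$. Suppose also that one of the following holds:*

*(i) $p\ge q_0$, and $D_{-\sigma}^*v_\nu''\to0$ for some $v_\nu''=v_\nu+o(1)$ in $\operatorname{Dom}D^*$;*

*(ii) $p=q_0-1$, and $v_\nu=D_{-\sigma}^*u_\nu+o(1)$ for a localized sequence $u_\nu$ in $\operatorname{Dom}D^*$.*

*Then $v_\nu\to0$.*

*Proof.* We first find a tame sequence $w_\nu$ of level $p+1$ such that
$$e^\lambda v_\nu=A_2^*w_\nu+o(1),\qquad Aw_\nu\to0 .\tag{13}$$

In case (i), write $e^\lambda v_\nu''=z_\nu+A_2^*w_\nu$ by Lemma 3. Then $Az_\nu\to0$ and $A_2^*z_\nu=e^\lambda D_{-\sigma}^*v_\nu''\to0$. So $z_\nu$ is tame, and (12) gives $z_\nu\to0$.

In case (ii), write $e^\lambda u_\nu=z_\nu+A_2^*w_\nu'$ by Lemma 3. Then $A_2^*z_\nu=e^\lambda v_\nu+o(1)$, so $w_\nu=z_\nu$ is tame and satisfies (13).

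Suppose that $\|v_\nu\|\to a>0$ along a subsequence. Consider the four bounded sequences
$$e^{-\lambda}v_\nu',\qquad A^*w_\nu,\qquad A_1^*w_\nu,\qquad A_2^*w_\nu .$$
Along a further subsequence, their real Gram matrices converge to the Gram matrix of vectors $x,y,y_1,y_2\in\mathbb R^4$. Since $A_1(e^{-\lambda}v_\nu')\to0$, we have $x\cdot y_1=0$. By (13) and (11),
$$x\cdot y_2=a^2,\qquad|x||y_2|\le e^{\operatorname{osc}\lambda}a^2,\qquad|y_1-y|^2+|y_2-y|^2\le\delta^2|y|^2 .$$

In particular, $y,y_1,y_2$ are nonzero. The angles $\vartheta_i$ between $y_i$ and $y$ are acute, and $\sin^2\vartheta_1+\sin^2\vartheta_2\le\delta^2$. Hence
$$\cos(\vartheta_1+\vartheta_2)\cos(\vartheta_1-\vartheta_2)=1-\sin^2\vartheta_1-\sin^2\vartheta_2\ge1-\delta^2 .$$
Thus the angle between $y_1$ and $y_2$ has cosine at least $1-\delta^2$, and so has sine at most $\delta_1$. Since $x\perp y_1$,
$$a^2=x\cdot y_2\le\delta_1|x||y_2|\le\delta_1e^{\operatorname{osc}\lambda}a^2 .$$
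This contradicts (10). $\square$

## 5. Regularity

We keep the choices of §4 and assume no a priori smoothness.

**Proposition 5.** *Let $v\in L^2(X)$ have level $p$, with $\Phi v\in H^s$. Suppose that there are $F,F'\in H^s$ of the same level with $v-F\in\operatorname{Dom}D$, $v-F'\in\operatorname{Dom}D^*$ and*
$$D(v-F)\in H^s,\qquad D^*(v-F')\in H^s .$$
*Suppose also that one of the following holds:*

*(i) $p\ge q_0$;*

*(ii) $p=q_0-1$, and there is $u\in\mathcal V$ of level $q_0$ such that $Du$, $D^*u-v$ and $\Phi u$ lie in $H^s$.*

*Then $v\in H^s$.*

*Proof.* In case (i), put $u=0$. Suppose that the pair $(v,u)$ is not in $H^s$. Bisecting $[0,s]$ gives numbers $a_\nu<b_\nu$, with a common limit $\sigma\in[0,s]$, such that $(v,u)\in H^{a_\nu}\setminus H^{b_\nu}$. Put
$$W_\nu=(\Lambda^{-b_\nu}+\varepsilon_\nu\Lambda^{-a_\nu})^{-1}.$$
By monotone convergence, we can choose $\varepsilon_\nu>0$ so small that the finite number $c_\nu=\|W_\nu v\|+\|W_\nu u\|$ is at least $\nu$. Let
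$$v_\nu=W_\nu v/c_\nu,\qquad u_\nu=W_\nu u/c_\nu .$$
Since $0\le W_\nu\le\Lambda^s$, we have $W_\nu g/c_\nu\to0$ for every $g\in H^s$. By self-adjointness, $v_\nu$ and $u_\nu$ are therefore weakly null.

Let $X_\nu=W_\nu\Lambda^{-b_\nu}$, so that $0\le X_\nu\le I$. On smooth forms,
$$W_\nu DW_\nu^{-1}=X_\nu D_{b_\nu}+(I-X_\nu)D_{a_\nu}.$$
By Lemma 1(a), this differs from $D_\sigma$ by an operator whose norm tends to zero. The same argument applies to the formal adjoint of $D$ and to $\Psi$. Thus
$$W_\nu D=(D_\sigma+o(1))W_\nu,\quad W_\nu D^*=(D_{-\sigma}^*+o(1))W_\nu,\quad W_\nu\Psi=(\Psi_\sigma+o(1))W_\nu,\tag{14}$$
with errors measured in operator norm.

By transposition, the first identity holds on every $f\in\operatorname{Dom}D$ with $f,Df\in H^{a_\nu}$, and then $W_\nu f\in\operatorname{Dom}D$. The analogous statements hold for $D^*$ and $\Psi$. Indeed, membership in $\operatorname{Dom}D$ is tested against $C_c^\infty(X)$, membership in $\operatorname{Dom}D^*$ is tested against $C^\infty(\bar X)$, and $W_\nu$ preserves both test spaces.

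Apply the third identity in (14) to $v$ and $u$. Since $\Psi_\sigma-\Psi$ is compact, $v_\nu$ and $u_\nu$ are localized. The first identity gives $D_\sigma v_\nu'\to0$ for $v_\nu'=W_\nu(v-F)/c_\nu=v_\nu+o(1)$.

In case (i), take $v_\nu''=W_\nu(v-F')/c_\nu$. By (14), Lemma 4(i) applies, and $v_\nu\to0$.

In case (ii), (14) gives $v_\nu=D_{-\sigma}^*u_\nu+o(1)$. So $v_\nu\to0$ by Lemma 4(ii). Then $D_{-\sigma}^*u_\nu\to0$, and (14) also gives $D_\sigma u_\nu\to0$. So $u_\nu\to0$ by Lemma 4(i).

Both cases contradict $\|v_\nu\|+\|u_\nu\|=1$. $\square$

### Proof of Theorem A

*Closed range.* Let $q_0\le q\le n-q_0$. Suppose that $f_\nu\rightharpoonup0$ in $L^2_{0,q}$, with $\bar\partial_bf_\nu\to0$ and $\bar\partial_b^*f_\nu\to0$. By (5), the sequences $\Psi^\pm f_\nu$ satisfy the hypotheses of Lemma 4(i) with $s=\sigma=0$, and $(I-\Psi^+-\Psi^-)f_\nu\to0$. Hence $f_\nu\to0$.

By Weyl's criterion, $0$ is not in the essential spectrum of $\Box_b$ in degree $q$. So both adjacent $\bar\partial_b$ operators have closed range.

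*Regularity.* Now let $q_0\le q\le n-q_0+1$ and $0\le s<\mathfrak s_{q_0}/\kappa$. Let $\Pi$ be the orthogonal projection onto $\operatorname{Ran}\bar\partial_b\subset L^2_{0,q}$. Let $\Pi'$ be the orthogonal projection onto $\operatorname{Ran}\bar\partial_b^*\subset L^2_{0,q-1}$.

**Claim.** *Let $v$ lie in one of these two ranges. Suppose that $\bar\partial_b(v-F)$ and $\bar\partial_b^*(v-F')$ lie in $H^s$ for some $F,F'\in H^s$. Then $v\in H^s$.*

We have $(\bar\partial_b+\bar\partial_b^*)v\in H^{s-1}$, so $v$ is microlocally in $H^s$ off $\Sigma$. In either setting $(\pm)$, the operators $\Phi\Psi$, $[D,\Psi]$ and $[D^*,\Psi]$ have order zero and are smoothing near $\Sigma$. So $\Psi v$ satisfies the initial hypotheses of Proposition 5, with data $\Psi F$ and $\Psi F'$, interchanged in $(-)$.

The level of $v$ is at least $q_0-1$. It can equal $q_0-1$ only when $v\in\operatorname{Ran}D^*$. In that case, write $v=D^*u$ with $u\perp\ker D^*$, so that $Du=0$. By ellipticity, $u$ is also in $H^s$ off $\Sigma$. Thus $\Psi u$ satisfies condition (ii) of Proposition 5.

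In all cases $\Psi^\pm v\in H^s$. Ellipticity gives $(I-\Psi^+-\Psi^-)v\in H^s$, and the Claim follows.

Let $F\in H^s$. The Claim applies to $v=\Pi'F$, since $\bar\partial_b(v-F)=0$ and $\bar\partial_b^*v=0$. It applies likewise to $\Pi F$. It then applies to $K_qF$ and $K_q^*F$, because
$$\bar\partial_bK_q=\Pi,\qquad\bar\partial_b^*K_q=0,\qquad\bar\partial_b^*K_q^*=\Pi',\qquad\bar\partial_bK_q^*=0 .$$
By the closed graph theorem, $\Pi$, $\Pi'$, $K_q$ and $K_q^*$ are bounded on $H^s$. By duality, they are bounded on $H^{-s}$. Finally, the projection onto $\ker\bar\partial_b$ is $I-\Pi'$, and
$$G_q=K_q^*K_q+K_{q+1}K_{q+1}^*,\qquad K_0=K_{n+1}=0 .\qquad\square$$

### Proof of Theorem B

On $\Omega$, the operator $\bar\partial$ has closed range in every degree. With $K_q=\bar\partial^*N_q$ and $K_{n+2}=0$, one has [St, Chapter 2]
$$N_q=K_q^*K_q+K_{q+1}K_{q+1}^*,\qquad\bar\partial N_q=K_{q+1}^* .$$
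It therefore suffices to prove the Claim for $q\ge q_0$, with $\bar\partial$ and $W^s(\Omega)$ in place of $\bar\partial_b$ and $H^s$.

Let $\mathcal P$ be the sum of $\bar\partial$ and its formal adjoint. The hypotheses show that $\mathcal Pv$ is the restriction of an element of $W^{s-1}(\mathbb C^{n+1})$. So $v\in W^s_{\rm loc}(\Omega)$. If $v$ has degree $q_0-1$, write $v=\bar\partial^*u$ with $\bar\partial u=0$. Then $u\in W^s_{\rm loc}(\Omega)$ too. As before, Proposition 5 applies to $\Psi v$, now in setting $(\Omega)$. It shows that $\Psi v$ lies in the tangential space $H^s$.

It remains to recover the normal derivatives. Let $\bar H_{(a,b)}$ be Hörmander's space of restrictions with $a$ full derivatives and $b$ additional tangential derivatives. If $f\in\bar H_{(a-1,b+1)}$ and $\partial_rf\in\bar H_{(a-1,b)}$, then $f\in\bar H_{(a,b)}$ [Hö, Appendix B.2].

For an integer $k\ge s$, we have $\Psi v\in\bar H_{(0,s)}\subset\bar H_{(s-k,k)}$. Also $\mathcal P\Psi v\in\bar H_{(s-1,0)}$. The coefficient $\frac12(e_{n+1}-e_{n+1}^*)$ of $\partial_r$ in $\mathcal P$ is invertible. So, as long as $k\ge1$, we get $\partial_r\Psi v\in\bar H_{(s-k,k-1)}$, and hence $\Psi v\in\bar H_{(s-k+1,k-1)}$. Iterating gives $\Psi v\in\bar H_{(s,0)}$. Thus $v\in W^s(\Omega)$. $\square$
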